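\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem{cor}[theorem]{Corollary}
\newtheorem{defn}[theorem]{Definition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{question}[theorem]{Question}
\def\pa{\partial}
\def\R{\mathbb R}
\def\Z{\mathbb Z}
\def\ep{\epsilon}
\def\lm{\lambda}
\def\sg{\sigma}
\def\sse{\subseteq}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\asdim}{asdim}
\DeclareMathOperator{\Cone}{Cone}

\title[Menger curve groups are tree bundles]{Hyperbolic groups with Menger curve boundary are tree bundles over the line}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{20F65, 20F67}
\keywords{Hyperbolic groups, metric graph bundles, Cannon--Thurston map, Menger curve}

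\begin{document}
\maketitle

\begin{abstract}
The Cayley graph of a hyperbolic free-by-cyclic group is a metric graph bundle over $\R$ whose fibers are trees.

\noindent We prove that {\em every} hyperbolic group whose boundary is the Menger curve is quasiisometric to such a bundle. This covers random groups, including those with property (T), and cocompact lattices of thick right-angled Fuchsian buildings. The boundary of each such group is therefore the image of a Cantor set under a uniformly finite-to-one Cannon--Thurston map, which factors through two dendrites.
\end{abstract}

\tableofcontents

\section{Introduction}

{\em Metric graph bundles}, introduced by Mj and Sardar \cite{MS}, describe the coarse geometry of group extensions. When the total space is hyperbolic and the fibers are uniformly quasiisometric to a nonelementary hyperbolic group, the boundary is well understood. The inclusion of a fiber has a Cannon--Thurston (CT) map \cite{Mi,MS}, as in the fibered $3$-manifolds of \cite{CT}. If the fibers have uniformly bounded valence, this map is surjective by Halder \cite{Ha}, and uniformly finite-to-one by Bhattacharyya, Halder, Lazarovich and Mj \cite{BHLM}. All of these theorems start from a bundle. In this paper we ask which groups are bundles, for the simplest fiber and base.

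\begin{question}\label{qsn}
Which hyperbolic groups are quasiisometric to a metric graph bundle over $\R$ whose fibers are uniformly quasiisometric to the trivalent tree $\mathbb T_3$?
\end{question}

Hyperbolic groups $F_n\rtimes\Z$ are examples. To our knowledge, all previously known examples are quasiisometric to one of these. The fibering theorems of Kielak \cite{Ki} and Kielak--Linton \cite{KL} give many such groups, under the hypotheses of virtual specialness and vanishing of $L^2$-Betti numbers. Hypotheses of this kind cannot be avoided in the algebraic problem: a hyperbolic group $F_n\rtimes\Z$ has Euler characteristic zero, and it is virtually special \cite{HW,Ag}. We show that none of them is needed for Question \ref{qsn}.

\begin{theorem}[see Theorem \ref{thm-main}]\label{thm-intro}
Suppose $G$ is a hyperbolic group and $\pa G$ is homeomorphic to the Menger curve. Then $G$ is quasiisometric to the total space of a metric graph bundle $\pi:Y\to\R$, where $Y$ has bounded valence and the fibers are uniformly quasiisometric to $\mathbb T_3$.
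\end{theorem}

In other words, $G$ is quasiisometric to the mapping telescope of a bi-infinite sequence of uniform quasiisometries of $\mathbb T_3$. The Menger curve is the generic boundary \cite{DGP}, so a generic hyperbolic group is ``coarsely free-by-cyclic''. This holds even when the group has property (T), in which case no finite index subgroup maps onto $\Z$.

For groups with nonplanar boundary and no elementary splitting, we obtain a complete answer to Question \ref{qsn}.

\begin{cor}\label{cor-char}
Suppose $G$ is a one-ended hyperbolic group which does not split over a virtually cyclic subgroup, and $\pa G$ is not planar. Then $G$ is quasiisometric to a bundle as in Question \ref{qsn} if and only if $\dim\pa G=1$.
\end{cor}

The boundary theory of bundles now applies to groups that need not have any fiber subgroup.

\begin{cor}\label{cor-CT}
Let $G$ and $Y$ be as in Theorem \ref{thm-intro}. The CT map of a fiber is a uniformly finite-to-one surjection from a Cantor set onto $\pa G$. It factors through surjections onto the boundaries of $\pi^{-1}[0,\infty)$ and $\pi^{-1}(-\infty,0]$, both of which are dendrites.
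\end{cor}

\begin{remark}
$(1)$ The bundle structure is not claimed to be $G$-invariant in any sense. We prove the theorem for a class of metric spaces, and the group is used only to check four properties of its boundary.

$(2)$ We do not treat Sierpi\'nski carpet boundaries. See Question \ref{qsn-planar}.

$(3)$ Several ideas are borrowed. A pair of interlaced trees in the boundary, one ascending and one descending, is modelled on the {\em zippers} of Calegari and Loukidou in the $2$-sphere \cite{CL1,CL2}. Meyer \cite{Me} built matings of trees scale by scale for expanding Thurston maps. Pushing chains up and down a height function is the method of Bieri--Neumann--Strebel and Bieri--Renz \cite{BNS,BR}, adapted to quasimorphisms by Heuer--Kielak \cite{HK}. Our proof that the fibers are trees is a coarse form of Bieri's theorem on normal subgroups of two-dimensional groups \cite{Bi}.
\end{remark}

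\noindent{\bf Some words on the proof.} Let $Z=\pa G$. At each scale $\lm^{-k}$ we draw two dense trees $T_k^+$ and $T_k^-$ in $Z$. Arcs in the Menger curve can be moved off each other, so the two trees can be drawn disjointly. Each tree also has {\em gaps}, which are places where nearby points are joined only by a long detour. Since $Z$ is one-dimensional, the gaps of the two trees can be kept apart as well.

We then choose a function $\theta_k$ on $Z$. It equals $+1$ along $T_k^+$ and at the gaps of $T_k^-$, and it equals $-1$ along $T_k^-$ and at the gaps of $T_k^+$. The bundle projection is the sum $h=\sum_k\theta_k$, truncated at the depth of the point.

The key statement is Proposition \ref{prop-curtain}: every edge can be swept into the tree $T^+$ through a $2$-chain on which $h$ increases linearly, and into $T^-$ through a $2$-chain on which $h$ decreases linearly. Slicing these chains shows that the level sets of $h$ are uniformly properly embedded. Adding them along a loop in a level set gives one filling above the level and one below it. In dimension two these fillings must agree, which forces the level set to be a quasi-tree.\smallskip

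\noindent{\bf Organization of the paper.} Section \ref{sec-prelim} lists the properties of the boundary that we use. The trees are built in Section \ref{sec-trees}, and the height function is studied in Section \ref{sec-height}. Section \ref{sec-main} proves the main theorem. Section \ref{sec-appl} contains examples, the proofs of the corollaries and some questions.

\section{Preliminaries}\label{sec-prelim}

Graphs are simplicial, with edges of length one. A {\em simplex} of a graph is a vertex or a closed edge. We write $B(z,a)$ for a closed ball and $N_a(E)$ for a closed neighborhood. We regard $\R$ as a graph with vertex set $\Z$.

\begin{defn}\textup{(\cite[Definition 1.5]{MS})}
A surjective simplicial map $\pi:Y\to\R$ from a connected graph is a {\em metric graph bundle} if the following hold.
\begin{enumerate}
\item Each fiber $F_n=\pi^{-1}(n)$ is connected, and there is one function $f$ such that $d_{F_n}\le f(d_Y)$ on the vertices of $F_n$ for all $n$.
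\item Every vertex of $F_n$ has a neighbor in $F_{n-1}$ and a neighbor in $F_{n+1}$.
\end{enumerate}
\end{defn}

\subsection{Four properties of the boundary}
Let $(Z,d)$ be a compact metric space, scaled so that $\diam Z=1/2$. We consider the following conditions.

\begin{itemize}
\item[(Z1)] $Z$ is doubling.
\item[(Z2)] There is $\Lambda\ge1$ such that any $x,y\in Z$ are joined by a path of diameter at most $\Lambda d(x,y)$.
\item[(Z3)] There is $\kappa\ge1$ such that, for every $a>0$, $Z$ is covered by two families $\mathcal A^+,\mathcal A^-$ of sets of diameter at most $\kappa a$, where distinct members of the same family are at distance greater than $3a$.
\item[(Z4)] For all $n\in\mathbb N$ and $\delta>0$ there is $\ep>0$ with the following property. Let $0<r\le1$, let $K$ be a graph with at most $n$ vertices, and let $f:K\to Z$ be continuous with $\diam f(K)\le nr$. Then there is a continuous $f':K\to Z$ such that $f'(c)\sse N_{\delta r}(f(c))$ for every simplex $c$, and $d(f'(c),f'(c'))\ge\ep r$ for all disjoint simplices $c,c'$.
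\end{itemize}

Condition (Z3) says that the capacity dimension of $Z$ is at most one \cite[Chapter 11]{BuS}. Condition (Z4) is a scale invariant form of the disjoint arcs property.

\begin{prop}\label{prop-group}
Suppose $G$ is hyperbolic and $Z=\pa G$, with a visual metric, is a Menger curve. Then $Z$ satisfies \textup{(Z1)--(Z4)}.
\end{prop}

\begin{proof}
For (Z1) see \cite{BS}. For (Z2) see \cite[Proposition 4]{BK} and \cite{Mac}. The capacity dimension of the boundary of a hyperbolic group equals its topological dimension \cite{BL}, which gives (Z3).

We first prove (Z4) at a fixed scale.\smallskip

\noindent{\em Claim}: Given $n$ and $\delta_1>0$, there is $\ep_1>0$ such that every map $f:K\to Z$ from a graph with at most $n$ vertices has a modification $f'$ as in (Z4), with $\delta_1,\ep_1$ in place of $\delta r,\ep r$.\smallskip

Fix a finite cover of $Z$ by sets of diameter less than $\delta_1/2$. The {\em type} of $f$ records $K$ and, for each simplex $c$, which members of the cover meet $f(c)$. There are finitely many types. Every map of a finite graph to the Menger curve is a uniform limit of embeddings \cite{Be}. For each type, choose one map of that type and an embedding within $\delta_1/2$ of it. This embedding serves as $f'$ for all maps of that type, and the Claim follows.\smallskip

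The Claim gives (Z4) when $(n+2)r\ge1$. Otherwise put $t=(n+2)r$ and pick $z\in f(K)$. By the approximate self-similarity of $\pa G$ \cite[Section 3]{BoK}, there is $g\in G$ with
\[
L_0^{-1}d(x,y)\le t\,d(gx,gy)\le L_0\,d(x,y)\qquad\text{for }x,y\in B(z,t),
\]
where $L_0$ depends only on $G$ and the metric. Choose $\delta_1$ with $\Lambda L_0(n+2)\delta_1<\min\{\delta,1\}$. Apply the Claim to $gf$ to obtain $f_1$, and set $f'=g^{-1}f_1$.

A point of $f_1(c)$ is joined to some $gw$, with $w\in f(c)$, by a path of diameter at most $\Lambda\delta_1$. Pull this path back by $g$ and follow it from $w$. As long as it stays in $B(z,t)$, it stays within $\min\{\delta,1\}r$ of $w$. So it never leaves $B(z,t)$. Hence $f'(c)\sse N_{\delta r}(f(c))\cap B(z,t)$, and disjoint simplices have images at distance at least $\ep_1t/L_0$.
\end{proof}

From now on $Z$ is any space satisfying (Z1)--(Z4).

An {\em $r$-net} is a maximal $r$-separated subset $V\sse Z$. Its graph $\Gamma(V)$ joins distinct points at distance at most $3r$. By (Z1), a ball of radius $Dr$ contains boundedly many points of $V$. Also, $V$ can be colored with boundedly many colors so that points of the same color are more than $Dr$ apart. Both bounds depend only on $Z$ and $D$. Subdividing paths gives the following fact.
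\begin{equation}\label{eq-conn}
\text{If $E\sse Z$ is path connected, then $V\cap N_r(E)$ spans a connected subgraph of $\Gamma(V)$.}
\end{equation}

\subsection{The hyperbolic approximation}
Let $\lm\ge6$ and $r_k=\lm^{-k}$. For each $k\ge0$ choose an $r_k$-net $V_k$, and write $\Gamma_k=\Gamma(V_k)$. Note that $V_0$ is a single point.

Let $X$ be the graph with vertex set $\bigsqcup_kV_k$ in which distinct vertices $x\in V_k$ and $y\in V_l$ are adjacent when $|k-l|\le1$ and $d(x,y)\le3r_{\min\{k,l\}}$. We call $k$ the {\em level} of $x\in V_k$. The letter $d$ always denotes the metric of $Z$, and $d_X$ denotes that of $X$.

The graph $X$ is a standard form of the hyperbolic approximation of $Z$ \cite[Chapter 6]{BuS}. We use the following known facts.
\begin{itemize}
\item $X$ is a visual hyperbolic graph with boundary $Z$, and it has bounded valence by (Z1).
\item If $Z=\pa G$ with a visual metric, then $X$ is quasiisometric to $G$ \cite{BS}.
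\item The asymptotic dimension of a visual hyperbolic space exceeds the capacity dimension of its boundary by at most one \cite[Chapter 12]{BuS}. So $\asdim X\le2$.
\end{itemize}

If $x\in V_k$, $y\in V_l$, $i\le\min\{k,l\}$ and $d(x,y)\le Dr_i$, then
\begin{equation}\label{eq-dist}
d_X(x,y)\le(k-i)+(l-i)+C(D).
\end{equation}
Indeed, by passing repeatedly to a nearest point of the previous net, we reach two points of $V_i$ at distance at most $(D+4)r_i$. By (Z1), (Z2) and \eqref{eq-conn}, these are at bounded distance in $\Gamma_i$.

\section{Two towers of trees in the boundary}\label{sec-trees}

\subsection{Drawing graphs}

\begin{lemma}\label{lem-draw}
There is $\ep\in(0,1]$, depending only on $Z$, such that the following holds. Let $V$ be an $r$-net with $r\le1$. Let $H$ consist of two disjoint copies of $\Gamma(V)$, labelled $+$ and $-$, with every edge divided into three. Then there is a continuous map $f:H\to Z$ such that:
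\begin{enumerate}
\item both copies of a vertex $u$ are mapped into $B(u,r)$, and both copies of an edge $uv$ are mapped into $B(u,(3\Lambda+1)r)$;
\item disjoint simplices of $H$ have images at distance at least $\ep r$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_0$ send both copies of each vertex $u$ to $u$, and both copies of each edge $uv$ to a path from $u$ to $v$ of diameter at most $3\Lambda r$. For $u\in V$, let $K_u$ be the union of the simplices of $H$ whose $f_0$-images meet $B(u,4r)$. There is $n$, depending only on $Z$, such that $K_u$ has at most $n$ vertices and $\diam N_r(f_0(K_u))\le nr$. Color $V$ with boundedly many colors so that the graphs $K_u$ of any one color are disjoint.

Put $\delta_1=1/(2\Lambda)$. Inductively, let $\ep_i$ be given by (Z4) for $(n,\delta_i)$, and put $\delta_{i+1}=\min\{\delta_i/2,\ \ep_i/(8\Lambda)\}$.

In round $i$, apply (Z4) with $\delta_i$ to the current map on each $K_u$ of color $i$. If this moves an endpoint of an edge outside these graphs, prolong the image of that edge by a path of diameter at most $\Lambda\delta_ir$. The new image of every simplex then lies within $\Lambda\delta_ir$ of its previous image.

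The total movement over all rounds is at most $r$, which gives (1). The total movement after round $i$ is at most $\ep_ir/4$. So disjoint simplices in a graph $K_u$ of color $i$ end at distance at least $\ep_ir/2$. Two simplices that lie in no common $K_u$ start more than $3r$ apart, and so end more than $r$ apart. This gives (2).
\end{proof}

\subsection{The towers}
When a spanning tree $T_k$ of $\Gamma_k$ is given, $[x,y]$ denotes the path in $T_k$ from $x$ to $y$. Its diameter is that of its vertex set, as a subset of $Z$. We identify the signs $\pm$ with $\pm1$.

\begin{prop}\label{prop-tower}
There are constants $A,C_0,M\ge1$, $C_1=2C_0+3$ and $\lm\ge20C_1$ for which the following objects exist:
\begin{itemize}
\item $(A/r_k)$-Lipschitz functions $\theta_k:Z\to[-1,1]$ for $k\ge0$;
\item for each sign $\sg$, spanning trees $T_k=T_k^\sg$ of $\Gamma_k$ and maps $s:V_k\to V_{k+1}$ and $p:V_{k+1}\to V_k$, which depend on $\sg$.
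\end{itemize}
For each sign $\sg$ and each $k$, they satisfy the following.
\begin{itemize}
\item[(T1)] For $x\in V_{k+1}$, the path $[x,spx]$ lies in $B(px,C_0r_k)$.
\item[(T2)] Let $u\in V_k$. Let $w$ be $su$, or a vertex of $[su,sv]$ for an edge $uv$ of $T_k$. Then $d(w,u)\le C_0r_k$, and $\theta_k=\sg$ on $B(w,2C_0r_{k+1})$.
\item[(T3)] Let $x,y\in V_{k+1}$ with $d(x,y)\le C_1r_{k+1}$. If $\diam[px,py]>Mr_k$, then $\theta_k=-\sg$ on $B(x,2C_0r_{k+1})$.
\end{itemize}
\end{prop}

\begin{proof}
\noindent\underline{Constants}: Let $\ep$ be as in Lemma \ref{lem-draw}. Let $q$ be a number of colors that suffices to color any $r$-net so that points of the same color are more than $10\Lambda r$ apart. Set
\begin{gather*}
C_0=10\Lambda(q+4)+2,\qquad C_1=2C_0+3,\qquad b=\Lambda C_1+C_0+2,\\
M=(\kappa+2)(2b+1),\qquad \eta_k=\frac{\ep r_k}{20\Lambda}.
\end{gather*}
None of $\ep,q,C_0,C_1,b,M$ depends on $\lm$. Now choose $\lm$ so large that
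\begin{equation}\label{eq-lambda}
(M+1+2C_0+C_1)\,r_{k+1}\le\eta_k .
\end{equation}
This inequality does not depend on $k$, and it implies $\lm\ge20C_1$.\smallskip

\noindent\underline{Blocks}: Apply (Z3) with $a=(2b+1)r_k$, and put
\[
D_k^\sg=Z\setminus N_a\Big(\bigcup\mathcal A^{-\sg}\Big).
\]
Since $D_k^\sg\sse\bigcup\mathcal A^\sg$, we have $d(D_k^+,D_k^-)\ge(2b+1)r_k$. A chain in $Z\setminus D_k^{-\sg}$ with steps of size at most $a$ stays within $a$ of a single member of $\mathcal A^\sg$. So such a chain has diameter at most $Mr_k$.

The {\em $\sg$-blocks} of level $k$ are the vertex sets of the components of the subgraph of $\Gamma_k$ spanned by $V_k\setminus D_k^{-\sg}$, together with the single points of $V_k\cap D_k^{-\sg}$. They partition $V_k$. Each spans a connected subgraph and has diameter at most $Mr_k$.

We construct $T_k^\sg$ by induction on $k$, so that every $\sg$-block spans a subtree. The tree $T_0^\sg$ is a point. Fix $\sg$, and suppose that $T_k=T_k^\sg$ is given.\smallskip

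\noindent\underline{Pieces}: Fix a map $f$ from Lemma \ref{lem-draw} for $V_k$, the same for both signs. Let $G_k^\sg\sse Z$ be the image of $T_k$, taken in the copy of $\Gamma_k$ labelled $\sg$. Let $u^\sg$ be the image of the vertex $u$. Then $d(G_k^+,G_k^-)\ge\ep r_k$.

The set $G_k^\sg$ is a union of compact path connected {\em pieces} of two kinds.
\begin{itemize}
\item For $u\in V_k$, the piece $S_u$ is the image of $u$ and of the thirds adjacent to $u$ of the edges of $T_k$ at $u$.
\item For an edge $e$ of $T_k$, the piece $m_e$ is the image of its middle third.
\end{itemize}
Two distinct pieces are at distance at least $\ep r_k$, unless they are $S_u$ and $m_e$ with $u\in e$, in which case they meet.

For a piece $E$, let $\widehat E$ be the set of points joined to $E$ by a path of diameter at most $\ep r_k/4$. It is path connected, and
\[
N_{5\eta_k}(E)\sse\widehat E\sse N_{\ep r_k/4}(E).
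\]
For $u\in V_k$, let $W_u$ be the set of points joined to $u^\sg$ by a path of diameter at most $2\Lambda r_k$. It is path connected and contains $B(u,r_k)$.

For $E\sse Z$, let $[E]$ be the set of $\sg$-blocks of level $k+1$ that meet $N_{r_{k+1}}(E)$. Call two blocks adjacent if an edge of $\Gamma_{k+1}$ joins them. By \eqref{eq-conn}, $[E]$ is connected if $E$ is path connected. By \eqref{eq-lambda}, the blocks in $[E]$ lie within $\eta_k$ of $E$. Hence $[\widehat E]$ and $[\widehat{E'}]$ are disjoint whenever $E$ and $E'$ are disjoint pieces.\smallskip

\noindent\underline{Construction of $T_{k+1}$}: Begin with a spanning tree of each $\sg$-block of level $k+1$. We will label every block by a vertex of $V_k$, adding edges as we go.

Let $\mathcal S$ be a connected set of blocks that contains a labelled block. To {\em grow into} $\mathcal S$ means to repeat the following step until all of $\mathcal S$ is labelled: choose an unlabelled block of $\mathcal S$ adjacent to a labelled block of $\mathcal S$, give it that label, and add one edge of $\Gamma_{k+1}$ joining the two blocks. Growth uses only labels that are already present in $\mathcal S$.

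For each $u\in V_k$, choose $su\in V_{k+1}$ within $r_{k+1}$ of $u^\sg$, and label its block $u$. Then perform the following rounds. In each round, the sets into which we grow are pairwise disjoint.
\begin{enumerate}
\item Grow into each $[S_u]$. All its blocks receive the label $u$.
\item For each edge $e=uv$ of $T_k$, grow into $[m_e]$. Exactly the labels $u$ and $v$ occur there. So two adjacent blocks of $[m_e]$ have labels $u$ and $v$, and we add one edge joining them.
\item Grow into each $[\widehat{S_u}]$.
\item Grow into each $[\widehat{m_e}]$.
\item In $q$ further rounds, one for each color of $V_k$, grow into $[W_u]$ for all $u$ of that color.
\end{enumerate}

After round (2), the labelled blocks and the added edges form a tree, because $T_k$ is a tree. Later growth preserves this. At the end every block is labelled, so we obtain a spanning tree $T_{k+1}$ of $\Gamma_{k+1}$ in which each block spans a subtree. Let $px$ be the label of the block of $x$.

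We record three properties.
\begin{itemize}
\item[(a)] Each set into which we grow lies in a ball of radius $5\Lambda r_k$ about a point of $V_k$. So each of the $q+4$ rounds increases the largest diameter of a path $[x,spx]$ by at most $10\Lambda r_k$. Since $d(su,u)\le2r_k$, this proves (T1).
\item[(b)] For an edge $e=uv$ of $T_k$, the path $[su,sv]$ lies in the blocks of $[S_u]\cup[m_e]\cup[S_v]$. So it lies in $B(u,C_0r_k)$ and within $(M+1)r_{k+1}$ of $G_k^\sg$.
\item[(c)] Every label in $[\widehat{S_u}]$ is $u$ or a neighbor of $u$ in $T_k$. Every label in $[\widehat{m_e}]$ is an endpoint of $e$ or a neighbor of one. So for any piece $E$, any two labels in $[\widehat E]$ are joined in $T_k$ by at most three edges.
\end{itemize}

\noindent\underline{The functions}: Put
\[
Z_k^\sg=N_{\eta_k}(G_k^\sg)\ \cup\ \Big(N_{br_k}(D_k^\sg)\setminus N_{2\eta_k}(G_k^{-\sg})\Big).
\]
We have $d(Z_k^+,Z_k^-)\ge\eta_k$. Hence
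\[
\theta_k=\max\{-1,\ 1-2\,d(\cdot,Z_k^+)/\eta_k\}
\]
equals $\sg$ on $Z_k^\sg$ for both signs, and it is $(A/r_k)$-Lipschitz with $A=40\Lambda/\ep$. Property (T2) follows from (b) and \eqref{eq-lambda}.\smallskip

\noindent\underline{Proof of (T3)}: Let $x,y$ be as in (T3). By (T1), $d(px,py)\le C_1r_k$.

Suppose that $d(px,D_k^{-\sg})>(\Lambda C_1+1)r_k$. By (Z2) and \eqref{eq-conn}, the points $px$ and $py$ then lie in one $\sg$-block. That block spans a subtree of $T_k$, so $\diam[px,py]\le Mr_k$, contrary to assumption. Therefore $B(x,\eta_k)\sse N_{br_k}(D_k^{-\sg})$.

Next suppose that $d(x,G_k^\sg)\le3\eta_k$. Then $x,y\in\widehat E$ for some piece $E$. By (c), $\diam[px,py]\le9r_k\le Mr_k$, again contrary to assumption. Therefore $B(x,\eta_k)$ misses $N_{2\eta_k}(G_k^\sg)$.

Thus $B(x,\eta_k)\sse Z_k^{-\sg}$, and (T3) follows from \eqref{eq-lambda}.
\end{proof}

\section{The height function}\label{sec-height}

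Fix the data of Proposition \ref{prop-tower}, and let $X$ be the hyperbolic approximation for this $\lm$. From now on, $C$ denotes constants that depend only on $Z$ and $\lm$.

Put $H_k=\sum_{j<k}\theta_j$. Summing a geometric series gives
\begin{equation}\label{eq-H}
|H_k(\zeta)-H_k(\xi)|\le AD\qquad\text{whenever }d(\zeta,\xi)\le Dr_k.
\end{equation}
Define the {\em height} of a vertex $x\in V_k$ by
\[
h(x)=H_k(x).
\]
By \eqref{eq-H}, $h$ is $L$-Lipschitz for $d_X$, where $L=1+3A$.

For a vertex $x$ and a sign $\sg$, define
\[
\Cone^\sg(x,C)=\{w:\ \sg h(w)\ge\sg h(x)+d_X(x,w)-C\}.
\]
We will use two properties without comment. If $y\in\Cone^\sg(x,C)$, then $\Cone^\sg(y,C')\sse\Cone^\sg(x,C+C')$. Moving $x$ or $w$ a bounded distance changes $C$ by a bounded amount.

\subsection{Chains}
All chains have coefficients in $\Z/2$. Let $P=P_\rho(X)$ be the Rips complex, whose simplices are the vertex sets of $d_X$-diameter at most $\rho$. We choose $\rho\ge3$ so large that the following hold.
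\begin{itemize}
\item $P$ is contractible \cite[III.$\Gamma$.3.23]{BH}.
\item Every set of vertices of levels $i$ and $i+1$ with diameter at most $(M+4C_0+C_1)\lm r_i$ in $Z$ spans a simplex. This is possible by \eqref{eq-dist}.
\end{itemize}
Write $\langle x,y\rangle$ for an edge of $P$, with $\langle x,x\rangle=0$. A $1$-cycle whose vertices span a simplex bounds a $2$-chain on those same vertices. We call this {\em capping} the cycle.

Fix a sign $\sg$ and a large level $J$. For $x\in V_k$ with $k\le J$, put $x^J=s^{J-k}x$, and define the {\em ray} of $x$ by
\[
\gamma(x)=\sum_{j=0}^{J-k-1}\langle s^jx,s^{j+1}x\rangle .
\]
For vertices $x,y$ of level at most $J$, let $\tau(x,y)$ be the path $[x^J,y^J]$ in $T_J$. A $1$-chain in a tree is determined by its boundary, so $\tau(x,y)+\tau(y,w)=\tau(x,w)$.

For an edge $\langle x,y\rangle$ of $P$, define the $1$-cycle
\[
\ell(x,y)=\langle x,y\rangle+\gamma(x)+\gamma(y)+\tau(x,y).
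\]
We write $\gamma^\sg,\tau^\sg,\ell^\sg$ when the sign matters.

\subsection{Curtains}
Call $w\in V_m$ a {\em descendant} of $u\in V_i$ if there are vertices $u=w_i,w_{i+1},\dots,w_m=w$ such that each $w_{l+1}$ is $sw_l$ or lies on $[sw_l,sv]$ for some neighbor $v$ of $w_l$ in $T_l$.

\begin{lemma}\label{lem-desc}
If $w\in V_m$ is a descendant of $u\in V_i$, then $d(w,u)\le2C_0r_i$ and $w\in\Cone^\sg(u,C)$. In particular, this holds for the vertices of $\gamma(u)$.
\end{lemma}

\begin{proof}
By (T2), $d(w,w_l)\le2C_0r_l$ for every $l$. Applying (T2) to $w_{l+1}$ then gives $\theta_l(w)=\sg$ for $i\le l<m$. By \eqref{eq-H},
\[
\sg h(w)=\sg H_i(w)+(m-i)\ge\sg h(u)+(m-i)-2AC_0 .
\]
By \eqref{eq-dist}, $d_X(u,w)\le(m-i)+C$.
\end{proof}

\begin{lemma}\label{lem-short}
\textup{(1)} Let $x,y\in V_i$ with $i\le J$ and $\diam[x,y]\le(M+2C_0\lm)r_i$. Then $\ell(x,y)$ bounds a $2$-chain supported in $\Cone^\sg(x,C)$.

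\textup{(2)} For $x\in V_i$ with $1\le i\le J$, the cycle $\ell(x,px)$ bounds a $2$-chain supported in $\Cone^\sg(x,C)$.
\end{lemma}

\begin{proof}
(1) For $i\le m\le J$, let $\alpha_m=[s^{m-i}x,s^{m-i}y]$. Comparing boundaries in the tree $T_{m+1}$ shows that $\alpha_{m+1}$ is the sum of the paths $[su,sv]$ over the edges $uv$ of $\alpha_m$.

Cap the cycle $\langle x,y\rangle+\alpha_i$. For each $m<J$ and each edge $uv$ of $\alpha_m$, cap the cycle
\[
\langle u,v\rangle+\langle u,su\rangle+\langle v,sv\rangle+[su,sv].
\]
The sum of these caps has boundary $\ell(x,y)$. All its vertices are descendants of vertices of $[x,y]$, and those are at bounded distance from $x$ in $X$. Now apply Lemma \ref{lem-desc}.

(2) By (T1), part (1) applies to the pair $x,spx$. The cycles $\ell(x,spx)$ and $\ell(x,px)$ differ by the boundary of the triangle on $x,px,spx$.
\end{proof}

\begin{prop}[Curtains]\label{prop-curtain}
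There is a constant $C_2$, independent of $J$, such that the following hold for each sign $\sg$.
\begin{enumerate}
\item For every vertex $x$ of level at most $J$, the ray $\gamma^\sg(x)$ lies in $\Cone^\sg(x,C_2)$.
\item For every edge $xy$ of $X$ with endpoints of level at most $J$, there is a $2$-chain $Q^\sg(x,y)$ in $P$, supported in $\Cone^\sg(x,C_2)$, with $\pa Q^\sg(x,y)=\ell^\sg(x,y)$.
\end{enumerate}
\end{prop}

\begin{proof}
Part (1) is contained in Lemma \ref{lem-desc}.

For (2), we first treat any pair $x,y\in V_k$ with $d(x,y)\le C_1r_k$. For $i\le k$, put $x_i=p^{k-i}x$ and $y_i=p^{k-i}y$. By (T1) and induction,
\[
d(x_i,y_i)\le C_1r_i\qquad\text{and}\qquad d(x,x_i)\le2C_0r_i .
\]
Let $j\le k$ be the largest index with $\diam[x_j,y_j]\le Mr_j$. It exists because $V_0$ is a point.

For $j<l<k$, apply (T3) to the pair $x_{l+1},y_{l+1}$. This gives $\theta_l(x)=-\sg$. So for $j\le i\le k$, \eqref{eq-H} yields
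\[
\sg h(x_i)\ge\sg H_i(x)-C\ge\sg h(x)+(k-i)-2-C .
\]
By \eqref{eq-dist}, $d_X(x,x_i)\le(k-i)+C$. Hence $x_i\in\Cone^\sg(x,C)$ for $j\le i\le k$. The same holds for $y_i$, which is at bounded distance from $x_i$.

Let
\[
\beta_i=\langle x_i,y_i\rangle+\langle y_i,y_{i-1}\rangle+\langle y_{i-1},x_{i-1}\rangle+\langle x_{i-1},x_i\rangle .
\]
Then
\[
\ell(x,y)=\ell(x_j,y_j)+\sum_{i=j+1}^k\big(\ell(x_i,x_{i-1})+\ell(y_i,y_{i-1})+\beta_i\big).
\]
We cap each $\beta_i$, and fill the other terms by Lemma \ref{lem-short}. Each filling lies in the cone of some $x_i$ or $y_i$ with $j\le i\le k$. So all of them lie in $\Cone^\sg(x,C)$, for one constant $C$ that does not depend on $k-j$.

This covers the edges of $X$ within a level. If $x\in V_k$ and $y\in V_{k+1}$ are adjacent, then $d(x,py)\le C_1r_k$. The cycle $\ell(x,y)$ differs from $\ell(x,py)+\ell(y,py)$ by the boundary of a triangle, so we conclude by the previous case and Lemma \ref{lem-short}(2).
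\end{proof}

\section{Main Theorem}\label{sec-main}

\begin{theorem}\label{thm-main}
Suppose $Z$ is a compact metric space satisfying \textup{(Z1)--(Z4)}. Then its hyperbolic approximation $X$ is quasiisometric to the total space of a metric graph bundle $\pi:Y\to\R$, where $Y$ has bounded valence and the fibers are uniformly quasiisometric to $\mathbb T_3$.
\end{theorem}

Theorem \ref{thm-intro} follows from this and Proposition \ref{prop-group}.

\subsection{The bundle}
Put $B=\rho L$ and $E=2B+C_2+\rho+1$. For $n\in\Z$, let $F_n$ be the graph with vertex set
\[
\{x:\ |h(x)-n|\le B\},
\]
in which distinct vertices are adjacent when $d_X(x,y)\le E$.

Let $Y$ be the disjoint union of the graphs $F_n$, together with an edge from $x\in F_n$ to $y\in F_{n+1}$ whenever $d_X(x,y)\le E$. Let $\pi:Y\to\R$ be the simplicial map that sends $F_n$ to $n$. The graph $Y$ has bounded valence.

\begin{lemma}\label{lem-lift}
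For every vertex $x$ of $X$ and every $n\in\Z$, one of the two rays of $x$, extended far enough, contains a vertex $w\in F_n$ with
\[
d_X(x,w)\le|h(x)-n|+B+C_2 .
\]
\end{lemma}

\begin{proof}
Choose $\sg$ with $\sg(n-h(x))\ge0$. Along the $\sg$-ray of $x$, the function $\sg h$ tends to $+\infty$, in steps of size at most $B$. So this ray meets $F_n$. The distance bound is Proposition \ref{prop-curtain}(1).
\end{proof}

In particular, each vertex of $F_n$ has neighbors in $F_{n-1}$ and in $F_{n+1}$.

The natural map from the vertices of $Y$ to those of $X$ is $E$-Lipschitz. Sending $x$ to its copy in $F_{\lfloor h(x)\rfloor}$ is a Lipschitz coarse inverse, since $B\ge L+2$. So $Y$ is quasiisometric to $X$.

\begin{prop}\label{prop-proper}
There is a function $f$ such that $d_{F_n}(x,y)\le f(d_X(x,y))$ for all $n$ and all vertices $x,y$ of $F_n$. Hence $\pi:Y\to\R$ is a metric graph bundle.
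\end{prop}

\begin{proof}
Let $\alpha$ be a geodesic in $X$ from $x$ to $y$, of length $D$. Put $R=(L+1)D+2B+C_2$. Let $W$ be the set of vertices that can be reached from $x$ by a path in $F_n$ whose vertices lie in the ball $B_X(x,R)$. Since $X$ has bounded valence, it is enough to show that $y\in W$. Suppose that $y\notin W$.

Let $Q$ be the sum of the chains $Q^+(a,a')+Q^-(a,a')$ over the edges $aa'$ of $\alpha$. The two copies of $\alpha$ in its boundary cancel, so
\[
\pa Q=\gamma^-(x)+\gamma^+(x)+\gamma^-(y)+\gamma^+(y)+\tau^-(x,y)+\tau^+(x,y).
\]
By Proposition \ref{prop-curtain}, we can take $J$ so large that $h>n$ on $\tau^+(x,y)$ and $h<n$ on $\tau^-(x,y)$, including their endpoints. By the same proposition, every vertex of $Q$ that belongs to $F_n$ lies in $B_X(x,R)$.

Say that an edge $\langle a,a'\rangle$ of $P$ {\em crosses} if $h(a)\le n<h(a')$. Let $\omega$ be the $1$-cochain that equals $1$ exactly on the crossing edges with $a\in W$.

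Consider a triangle of $Q$ that has a crossing edge. It has exactly two crossing edges. Its vertices lie in $F_n\cap B_X(x,R)$ and are pairwise adjacent in $F_n$, so either all or none of them belong to $W$. Therefore $\omega(\pa Q)=0$.

On the other hand, the path $\gamma^-(x)+\gamma^+(x)$ has an odd number of crossing edges. Their endpoints lie in $F_n$ within $2B+C_2\le E$ of $x$, and so belong to $W$. The crossing edges of $\gamma^\pm(y)$ have their endpoints in $F_n\cap B_X(x,R)$ within $E$ of $y$. These endpoints do not belong to $W$, since $y\notin W$. The paths $\tau^\pm(x,y)$ have no crossing edges. Therefore $\omega(\pa Q)=1$, a contradiction.
\end{proof}

\subsection{The fibers are quasi-trees}

\begin{lemma}\label{lem-fill}
There are constants $\rho'$ and $R_0$ such that the following holds for all $n$. Let $c$ be a $1$-cycle made of edges of $X$ and lying within distance $E$ of $F_n$. Then $c$ bounds a $2$-chain of $P_{\rho'}(X)$ supported within distance $R_0$ of $c$.
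\end{lemma}

\begin{proof}
Take $J$ larger than the levels of all vertices of $c$. Let $z^\sg$ be the sum of the chains $Q^\sg(x,y)$ over the edges $xy$ of $c$. In $\pa z^\sg$, the rays cancel in pairs. The paths $\tau^\sg$ add up to a cycle in the tree $T_J^\sg$, which is zero. So $\pa z^\sg=c$. By Proposition \ref{prop-curtain}, every vertex $w$ of $z^\sg$ satisfies
\begin{equation}\label{eq-fill}
d_X(w,c)\le\sg\,(h(w)-n)+C .
\end{equation}

Since $\asdim X\le2$, the vertices of $X$ can be partitioned into sets of diameter at most some $D_0$, so that each simplex of $P$ meets at most three of them. Collapsing these sets gives a simplicial map $\phi:P\to N$ onto a complex of dimension at most two.

The $2$-cycle $z^++z^-$ is a boundary in $P$, because $P$ is contractible. Its image is then a boundary in $N$, and so it is zero. Thus $\phi_\#z^+=\phi_\#z^-$.

It follows that each vertex of this common chain is a set of the partition that contains a vertex $w^+$ of $z^+$ and a vertex $w^-$ of $z^-$. Adding the two inequalities \eqref{eq-fill} gives
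\[
d_X(w^+,c)+d_X(w^-,c)\le h(w^+)-h(w^-)+2C\le LD_0+2C .
\]

Choose a point in each set of the partition. This defines a simplicial map $\psi:N\to P_{\rho'}(X)$, where $\rho'=\rho+2D_0$. The chain $\psi_\#\phi_\#z^+$ lies in a bounded neighborhood of $c$, and its boundary is $\psi_\#\phi_\#c$. Finally, $c+\psi_\#\phi_\#c$ bounds the sum of the caps, in $P_{\rho'}(X)$, of the quadrilaterals $x,y,\psi\phi y,\psi\phi x$ over the edges $xy$ of $c$.
\end{proof}

\begin{prop}\label{prop-tree}
The graphs $F_n$ are uniformly quasiisometric to trees of uniformly bounded valence.
\end{prop}

\begin{proof}
Write $F=F_n$. We check Manning's bottleneck criterion \cite[Theorem 4.6]{Man}, in which the quasiisometry constants depend only on the bottleneck constant.

Let $g$ be a geodesic in $F$ between vertices $a$ and $a'$, and let $m$ be a vertex of $g$. Suppose that an edge path $g'$ in $F$ from $a$ to $a'$ avoids $B_F(m,\Delta)$. We show that $\Delta$ is bounded independently of $n$, $g$ and $g'$.

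Replace each edge of $g$ and of $g'$ by a geodesic of $X$. This gives a cycle $c$, which bounds a chain $z$ as in Lemma \ref{lem-fill}. For each vertex $w$ of $X$ within distance $R_0+E$ of $g\cup g'$, choose a nearest vertex $\nu(w)$ of $g\cup g'$.

Work in the complete graph on the vertices of $g\cup g'$. There, $g+g'$ is a sum of $\nu$-images of two kinds of cycles: boundaries of triangles of $z$, and cycles formed by an edge of $g$ or $g'$ together with the geodesic that replaces it. By Proposition \ref{prop-proper}, all these image cycles have $d_F$-diameter at most some constant $\Delta_0\ge1$. Assume that $\Delta\ge2\Delta_0$.

Let $\chi(u)=1$ if $d_F(a,u)<d_F(a,m)$, and $\chi(u)=0$ otherwise. Let $\omega\langle u,u'\rangle=1$ exactly when $u,u'\in B_F(m,\Delta)$ and $\chi(u)\ne\chi(u')$.

Suppose that a cycle of diameter at most $\Delta_0$ has an edge $\langle u,u'\rangle$ on which $\omega=1$. Then $u$ and $u'$ lie on $g$, and $m$ lies between them. So the whole cycle lies in $B_F(m,2\Delta_0)$, where $\omega$ is the coboundary of $\chi$. Hence $\omega$ vanishes on every cycle of diameter at most $\Delta_0$, and $\omega(g+g')=0$.

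But $\omega(g)=1$ and $\omega(g')=0$. This contradiction shows that $\Delta<2\Delta_0$. So $F$ is uniformly quasiisometric to a simplicial tree.

We may assume that the quasiisometry sends vertices to vertices, and replace the tree by the convex hull of the image. Every edge of this hull lies on the path joining the images of two adjacent vertices of $F$. Since $F$ has bounded valence, so does the hull, with a bound independent of $n$.
\end{proof}

\subsection{The fibers are bushy}

\begin{lemma}\label{lem-double}
There is $R_1$ such that, for all $n$, every finite set $U$ of vertices of $F_n$ has at least $2|U|$ vertices in its $R_1$-neighborhood in $F_n$.
\end{lemma}

\begin{proof}
Let $x\in F_n$ have level $k$, and let $t\ge1$ be an integer. Since $Z$ is path connected and has diameter $1/2$, every number in $[0,r_k/4]$ occurs as a distance from $x$. So there are at least $\lm^t/C$ points $y\in V_{k+t}$ within $r_k/2$ of $x$, at mutual distances greater than $4C_0r_{k+t}$. By \eqref{eq-H}, each satisfies $|h(y)-n|\le B+A+t$.

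By Lemma \ref{lem-lift}, a ray of each such $y$ contains a vertex $w\in F_n$ whose level lies in $[k+t,\,k+2t+C]$. By Lemma \ref{lem-desc}, $d(w,y)\le2C_0r_{k+t}$. So these vertices $w$ are distinct, and they satisfy $d(w,x)\le r_k$. Call their set $\Phi(x)$.

A given vertex $w$ lies in $\Phi(x)$ for at most $C(t+1)$ vertices $x$. Indeed, there are at most $t+C$ possible levels for $x$, and boundedly many choices at each level. Hence
\[
\Big|\bigcup_{x\in U}\Phi(x)\Big|\ge\frac{\lm^t}{C(t+1)}\,|U| .
\]
Fix $t$ so that the factor on the right is at least $2$. By \eqref{eq-dist} and Proposition \ref{prop-proper}, $\Phi(x)$ lies within bounded distance of $x$ in $F_n$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-main}]
It remains to identify the fibers. By Proposition \ref{prop-tree}, $F_n$ is uniformly quasiisometric to a tree $T$ of bounded valence. By Lemma \ref{lem-double} and the quasiisometry invariance of nonamenability, $T$ has Cheeger constant bounded below, uniformly in $n$. So the finite subsets of $T$ with at most two boundary edges have uniformly bounded size.

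It follows that the union $T'$ of the bi-infinite geodesics of $T$ is nonempty and uniformly cobounded in $T$. It also follows that paths of valence two vertices in $T'$ have uniformly bounded length. Thus $T'$ is a bushy tree of bounded valence. Such a tree is quasiisometric to $\mathbb T_3$, with constants depending only on these bounds \cite[Section 2]{MSW}.
\end{proof}

\section{Examples and Applications}\label{sec-appl}

\subsection{Examples}
Theorem \ref{thm-intro} applies to the following groups.

\subsubsection{Random groups}
A random group at density less than $1/2$ is, with overwhelming probability, hyperbolic with Menger curve boundary \cite{DGP}. At densities greater than $1/3$ it also has property (T) \cite{Zu,KoKo}. So a hyperbolic $\mathbb T_3$-bundle over $\R$ can be quasiisometric to a Kazhdan group.

\subsubsection{Fuchsian buildings}
The thick right-angled Fuchsian buildings have Menger curve boundary and admit cocompact lattices. Bourdon computed their conformal dimensions, and the values are dense in $(1,\infty)$ \cite{Bou}. So the conformal dimensions of hyperbolic $\mathbb T_3$-bundles over $\R$ are dense in $(1,\infty)$.

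\subsection{Proofs of the corollaries}

\begin{proof}[Proof of Corollary \ref{cor-char}]
Suppose that $\dim\pa G=1$. By Kapovich and Kleiner \cite[Theorem 1]{KK}, $\pa G$ is a circle, a Sierpi\'nski carpet or a Menger curve. The first two are planar. So Theorem \ref{thm-intro} applies.

Conversely, suppose that $G$ is quasiisometric to a bundle as in Question \ref{qsn}. The preimages of intervals of any given length are uniformly coarsely equivalent to trees. The Hurewicz theorem of Bell and Dranishnikov \cite{BD} then gives $\asdim G\le2$. By \cite{BL}, $\dim\pa G=\asdim G-1\le1$. Equality holds because $G$ is one-ended.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor-CT}]
The space $Y$ is hyperbolic, with boundary $\pa G$. Its fibers are uniformly hyperbolic, have uniformly bounded valence, and have uniformly coarsely surjective barycenter maps. Also, $\pa F_0$ is a Cantor set.

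Let $Y^\pm$ be the preimages of the two rays at $0$. They are hyperbolic \cite[Remark 4.4]{MS}, and their boundaries are dendrites \cite[Proposition 2.5.2]{Bow}. The inclusions $F_0\to Y^\pm\to Y$ have CT maps \cite{MS,KS}, and these maps are surjective by \cite[Theorem 6.1]{Ha}. Their composite is the CT map of $F_0\to Y$, which is uniformly finite-to-one by \cite[Theorem A]{BHLM}.
\end{proof}

\subsection{Questions}
Condition (Z4) fails for the carpet and for the sphere. In those cases the two trees cannot cross, and they would have to be chosen dual to each other.

\begin{question}\label{qsn-planar}
$(1)$ Is every hyperbolic group with Sierpi\'nski carpet boundary quasiisometric to a $\mathbb T_3$-bundle over $\R$?

$(2)$ Is every doubling, linearly locally connected $2$-sphere the boundary of a hyperbolic $\mathbb H^2$-bundle over $\R$?
\end{question}

Our construction also uses that the base has only two ideal points.

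\begin{question}
Is $\mathbb H^4$ quasiisometric to an $\mathbb H^2$-bundle over $\mathbb H^2$?
\end{question}

A negative answer would show that no closed hyperbolic $4$-manifold is a surface bundle over a surface.

\end{document}
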